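\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\bL}{\mathbf L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fb}{\mathfrak b}
\newcommand{\pd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Bispectral operators in several variables]{Bispectral differential operators in several variables and complex reflection groups}
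\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the bispectral problem for systems of $d$ commuting differential operators in $d$ variables with constant principal symbols, asymptotically constant coefficients and noncharacteristic poles. The dimension and the orders are arbitrary. Such a system is bispectral if and only if it is a rational Darboux transform of a Calogero--Moser system attached to a finite linear group. With no condition at infinity, we show that bispectrality still forces the presence of a spherical rational Cherednik algebra. For Schr\"odinger operators we deduce that the potential comes from a generalized locus configuration.
\end{abstract}

\maketitle

\section{Introduction}

Many special functions solve two eigenvalue problems at once, one in the argument and one in the spectral parameter. Duistermaat and Gr\"unbaum \cite{DG} asked for all differential operators whose eigenfunctions have this property. In $d$ variables one looks for commuting operators $L_1,\dots,L_d$ in $x$ and operators $\Lambda_1,\dots,\Lambda_d$ in $z$ with
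\begin{subequations}\label{bisp}
\begin{align}
L_j\psi(x,z)&=f_j(z)\psi(x,z),\\
\Lambda_j\psi(x,z)&=\theta_j(x)\psi(x,z),
\end{align}
\end{subequations}
for $j=1,\dots,d$. Iliev \cite{I} formulates this problem for difference operators and constructs a family of multivariate Meixner solutions, with an involution that exchanges the two sides. We ask for all solutions, in the original setting of differential operators.

In one variable there are classification theorems for operators of order two \cite{DG}, rank one \cite{W} and prime order \cite{H}, and for Fuchsian operators \cite{HM}. Bakalov, Horozov and Yakimov \cite{BHY} proposed to reduce a general solution to one governed by the Weyl algebra or a Bessel algebra.

In several variables many constructions are known. They include the rational Calogero--Moser systems of complex reflection groups \cite{DO,EG}, the locus configurations of Chalykh, Feigin and Veselov \cite{CFV}, the Darboux transformations of Berest and Kasman \cite{BK}, and the shift operators for generalized locus configurations of Berest and Chalykh \cite{BC}. The converse results that we know of concern Schr\"odinger operators and assume part of the answer. They start from an intertwiner with the Laplacian or a Baker--Akhiezer function \cite{BV,CFV}, or from a potential that is already a sum of inverse squares of linear forms \cite{T}.

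Here we prove a converse in every dimension and for operators of any order. Suppose that the $L_j$ have constant, algebraically independent principal symbols, that their coefficients are rational and asymptotically constant, and that no polar hypersurface is characteristic for all of them. Theorem~\ref{main} states that \eqref{bisp} has a solution if and only if, after a translation and a conjugation by a function,
\begin{equation}\label{intro}
L_jS=S\,L_{P_j},\qquad j=1,\dots,d.
\end{equation}
Here the $L_{P_j}$ are Calogero--Moser operators of a finite group $W\subset GL_d(\C)$, and $S\neq0$ is a $W$-invariant differential operator with rational coefficients. The group, the coupling constants and $S$ are all constructed from bispectrality. The condition on the poles is automatic when the symbols have no common nontrivial zero, and it cannot be omitted in general.

Theorem~\ref{structure} needs no condition at infinity. It shows that spherical Cherednik algebras play in $d$ variables the role proposed in \cite{BHY} for the Weyl and Bessel algebras. We do not treat difference operators. Nor do we list the operators $S$ in \eqref{intro}; such a list would include the classification of locus configurations, which is stated as open in \cite{BC}.

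Section~\ref{s2} contains the definitions and the construction of $W$. Section~\ref{s3} is the core of the paper. There we show that every pole is a regular singularity with constant exponents, and we describe the formal solutions along it. The use of weight filtrations goes back to Dixmier \cite{D}; see also \cite{HM}. The two main theorems are proved in Section~\ref{s4}, where the passage from local conditions to a bimodule and a shift operator is inspired by \cite{BC}. Section~\ref{s5} deals with the shape of the poles and with Schr\"odinger operators, and Section~\ref{s6} with examples.

\section{Commuting systems and finite groups}\label{s2}

\subsection{Notation and definitions}
Let $V=\C^d$, $x\in V$ and $\xi\in V^*$. We write $\ord X$ and $\sigma(X)$ for the order and principal symbol of a differential operator. The Poisson bracket is normalized by $\{\xi_i,x_j\}=\delta_{ij}$. The degree of a rational function is the degree of its numerator minus that of its denominator.

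\begin{Definition}
A \emph{system} is a $d$-tuple $\bL=(L_1,\dots,L_d)$ of commuting differential operators with holomorphic coefficients on a polydisc in $V$, whose principal symbols $p_j(\xi)$ do not depend on $x$ and are algebraically independent. We put $N_j=\ord L_j$, and we allow polydiscs to shrink.

The system is \emph{bispectral} if \eqref{bisp} holds for a holomorphic $\psi\neq0$, differential operators $\Lambda_j$ in $z\in\C^d$, and functions with $df_1\wedge\dots\wedge df_d\neq0$ and $d\theta_1\wedge\dots\wedge d\theta_d\neq0$. Two systems are \emph{equivalent} if they differ by a translation and a conjugation by a nowhere vanishing function.
\end{Definition}

Equivalence preserves bispectrality. We shall see that every bispectral system is equivalent to one with rational coefficients.

\begin{Definition}
Let $\bL$ have rational coefficients, and let $\Sigma$ be the set of irreducible hypersurfaces along which some coefficient has a pole. We call $\bL$ \emph{noncharacteristic} if for each $Z\in\Sigma$ some $p_j$ is nonzero on the conormal at a generic point of $Z$. We call $\bL$ \emph{asymptotically constant} if each coefficient is a constant plus a rational function of negative degree.
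\end{Definition}

For generic $\xi$ the vectors $v_j(\xi)=\pd p_j/\pd\xi$ form a basis of $V$, and $\{p_j,\cdot\}$ is differentiation in $x$ along $v_j(\xi)$. Let $s_j(x,\xi)$ be the part of degree $N_j-1$ of the full symbol of $L_j$. Define a one-form $\omega_\xi$ in $x$ by
\begin{equation}\label{omega}
\omega_\xi(v_j(\xi))=s_j(x,\xi),\qquad j=1,\dots,d.
\end{equation}
Commutativity gives $\{p_i,s_j\}=\{p_j,s_i\}$, so $\omega_\xi$ is closed. Replacing $L_j$ by $e^{-\varphi}L_je^{\varphi}$ adds $d\varphi$ to $\omega_\xi$.

\subsection{Calogero--Moser systems}\label{ssCM}
Let $W\subset GL(V)$ be a finite group. Put $K=\C(V)^W$, and let $R$ be the ring of $W$-invariant differential operators with rational coefficients. This is the ring of differential operators of the field $K$.

A \emph{reflection} is an element $w\in W$ whose fixed set is a hyperplane $\alpha_w=0$, called a \emph{mirror}. We do not require $W$ to be generated by reflections. For a conjugation-invariant function $c$ on the reflections, the Dunkl operators
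\begin{equation}\label{dunkl}
T_v=\pd_v+\sum_w c(w)\frac{\alpha_w(v)}{\alpha_w(x)}\,w,\qquad v\in V,
\end{equation}
commute \cite{DO}. They differ from the usual ones by conjugation with a product of powers of the $\alpha_w$.

The $W$-invariant elements of the algebra generated by $\C[V]$, $W$ and the $T_v$ act on $K$ as differential operators. These operators form the \emph{spherical Cherednik algebra} $H=H(W,c)\subset R$. For $P\in\C[V^*]^W$, the \emph{Calogero--Moser operator} $L_P\in H$ is the one induced by $P(T)$. The coefficients of $L_P-P(\pd)$ have negative degree.

We use two standard facts \cite{EG,EM}. The first is the Poincar\'e--Birkhoff--Witt theorem, and the second comes from the symmetry of the defining relations.
\begin{itemize}
\item[(H1)] For the filtration by order, $\operatorname{gr}H=\C[V\times V^*]^W$.
\item[(H2)] There is an anti-isomorphism $\fb$ from $H$ onto a spherical Cherednik algebra for $W$ acting on $V^*$, with $\fb(L_P)=P(z)$.
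\end{itemize}
By (H2), each $\ad L_P$ is locally nilpotent on $H$.

\subsection{The symmetry group}
For a system $\bL$, let $F$ be the algebra of differential operators with meromorphic coefficients that are killed by a power of each $\ad L_j$. Let $F_0$ be the algebra of functions in $F$. We say that $\bL$ satisfies the \emph{ad-condition} if $F_0$ contains $\theta_1,\dots,\theta_d$ with $d\theta_1\wedge\dots\wedge d\theta_d\neq0$. The next lemma is the argument of \cite{DG}.

\begin{Lemma}\label{adc}
A bispectral system satisfies the ad-condition.
\end{Lemma}

\begin{proof}
If an operator $X$ in $x$ kills $\psi$, then so does $[X,\theta_j]$. Iterated commutators turn a nonzero $X$ into a nonzero function, so $X=0$. If $X\psi=Y\psi$ for an operator $Y$ in $z$, then $[L_i,X]\psi=[Y,f_i]\psi$. Hence $(\ad L_i)^n\theta_j=0$ for $n>\ord\Lambda_j$.
\end{proof}

\begin{Proposition}\label{group}
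Let $\bL$ satisfy the ad-condition. After $\bL$ is replaced by an equivalent system, there is a finite group $W\subset GL(V)$ with the following properties.
\begin{itemize}
\item[(i)] $F_0\subset\C[V]^W$, and its field of fractions is $K$.
\item[(ii)] $F\subset R$, and for every $X\in R$ there is a nonzero $\theta\in F_0$ with $\theta X\in F$.
\item[(iii)] $\sum_{w\in W}\omega_{w\xi_0}=0$ for some $\xi_0$ at which the $v_j$ form a basis.
\item[(iv)] The operators in $F$ have poles only along $\Sigma$.
\end{itemize}
If the original coefficients are rational, the conjugation creates no new polar hypersurfaces and preserves asymptotic constancy.
\end{Proposition}

\begin{proof}
For $X\in F$, the symbol $\sigma(X)$ is killed by a power of each $\{p_j,\cdot\}$. It is therefore polynomial in $x$. In particular $F_0\subset\C[V]$, and $\C(V)$ is a finite extension of the fraction field $K_0$ of $F_0$. Taking commutators with the $\theta_i$ shows that
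\begin{equation}\label{symb}
\sigma(X)\Big(x,\sum_i\zeta_i\,d\theta_i(x)\Big)\in F_0[\zeta_1,\dots,\zeta_d]\qquad\text{for } X\in F.
\end{equation}

A $K_0$-embedding of $\C(V)$ into its algebraic closure is given by a germ $g$ of an algebraic map from $V$ to $V$ that preserves every function in $F_0$. By \eqref{symb} with $X=L_j$, the transpose of $dg$ preserves every $p_j$. The linear maps with this property form a finite group, since the generic fibres of $(p_1,\dots,p_d)$ are finite. Thus $dg$ is constant and $g$ is affine. So $\C(V)/K_0$ is a Galois extension whose group $W$ consists of affine maps. We translate a fixed point of $W$ to the origin. This gives (i), and each $p_j$ is $W$-invariant.

The form $|W|^{-1}\sum_w\omega_{w\xi_0}$ is closed, so we can remove it by a conjugation. This gives (iii). The coefficients of this form are constant linear combinations of coefficients of $\bL$, which proves the last sentence of the proposition.

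Functions act ad-nilpotently on $F$, so the operators $\theta^{-1}X$ with $0\neq\theta\in F_0$ and $X\in F$ form a ring $R_1$. The derivatives of order $N_j-1$ of the $p_j$ span all linear forms in $\xi$, since otherwise the $p_j$ would depend on fewer than $d$ variables. Commuting the $L_j$ with the $\theta_i$ and taking $K$-linear combinations, we find operators $\nabla_i=\pd/\pd\theta_i+a_i(x)$ in $R_1$. By \eqref{symb} and induction on the order, $R_1=\bigoplus_\beta K\nabla^\beta$.

Express $L_j$ in this basis, and let $\tilde L_j\in R$ be the result of replacing $\nabla_i$ by $\pd/\pd\theta_i$. If $\tilde\omega_\xi$ is defined from the $\tilde L_j$ by \eqref{omega}, then
\[
\omega_\xi=\tilde\omega_\xi+\sum_ia_i\,d\theta_i .
\]
The form $\sum_w\tilde\omega_{w\xi_0}$ is rational and $W$-invariant. By (iii), $a_i\in K$. Hence $R_1=R$, which is (ii).

Finally, suppose that $X\in F$ has a pole along $Z=\{t=0\}\notin\Sigma$. Let $\rho$ be the highest homogeneous part of its full symbol that has such a pole. Computing modulo operators regular along $Z$, we see that $\{p_j,\cdot\}^n\rho$ is regular for large $n$. But $\{p_j,t\}$ is nonzero on $Z$ for some $j$, and then each bracket raises the order of the pole. This contradiction proves (iv).
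\end{proof}

\section{Local structure at a pole}\label{s3}

Let $\bL$ be as in Proposition~\ref{group}. Fix an irreducible hypersurface $Z$ and an operator $L=L_j$, of order $N$, for which $Z$ is not characteristic. The subgroup $W_Z$ fixing $Z$ pointwise is cyclic. Let $e$ be its order; thus $e=1$ unless $Z$ is a mirror. The orders along $Z$ of the nonzero elements of $K$ form the group $e\Z$.

Choose $u\in K$ of order $e$ along $Z$. Choose $y_1,\dots,y_{d-1}\in K$ whose restrictions to $Z$ are defined and algebraically independent. The completion of $K$ along $Z$ is $k((u))$, where $k$ is a finite extension of $\C(y)$. Put $t=u^{1/e}$ and $D=t\pd_t$. Then $(t,y)$ are holomorphic coordinates on $V$ near a generic point of $Z$, and
\[
R\subset\cA:=k((u))[D,\pd_{y_1},\dots,\pd_{y_{d-1}}].
\]
The principal symbol of $L$ is regular and noncharacteristic. Hence $e$ divides $N$ and
\begin{equation}\label{expand}
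t^NL=aD^N+\sum c_{i,l,\beta}\,t^{-i}D^l\pd_y^\beta,\qquad a\in k^\times,\quad c_{i,l,\beta}\in k,
\end{equation}
where every term of the sum with $l+|\beta|=N$ has $i<0$. We write $O(t)$ for a sum of terms with $i<0$.

\subsection{Regularity}
\begin{Lemma}\label{regular}
After conjugation by $e^\varphi$ for some $\varphi\in u^{-1}k[u^{-1}]$, we have
\begin{equation}\label{form}
t^NL=a\,b(D)+O(t),
\end{equation}
where $b\in k[D]$ is monic of degree $N$.
\end{Lemma}

\begin{proof}
Fix an irrational $\ep\in(0,1/N)$. Call a term of the sum in \eqref{expand} \emph{bad} if $i+\ep|\beta|>0$. This means that $i>0$, or that $i=0$ and $\beta\neq0$. A bad term has $l+|\beta|<N$. Set
\[
\kappa=\max_{\text{bad terms}}\frac{i+\ep|\beta|}{N-l-|\beta|},
\]
with $\kappa=0$ if there are no bad terms. Only finitely many values of $\kappa$ lie below a given bound, so we may choose the conjugate of $L$ for which $\kappa$ is least. It still acts ad-nilpotently on $F_0$. Suppose that $\kappa>0$.

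Give $k$, $t$, $D$, $\pd_{y_i}$ the weights $0$, $-1$, $\kappa$, $\kappa+\ep$. The graded ring is commutative. Denote the leading form of $X$ by $\bar X$, and put $E=\bar D$, $\eta_i=\bar\pd_{y_i}$ and $\ell=\bar L$. A commutator lowers the weight by at least $\kappa$. For the resulting Poisson bracket, $\{E,t\}=t$, while $k$ and $\eta$ are central.

The form $t^N\ell$ consists of $aE^N$ and the bad terms that attain the maximum. Since $\ep$ is irrational, these terms share the same values of $i/(N-l-|\beta|)$ and $|\beta|/(N-l-|\beta|)$. So they share the same value $\gamma\geq0$ of $i/(N-l)$. Therefore
\[
\ell=t^{-N(1+\gamma)}q(\rho),\qquad \rho=t^\gamma E,
\]
where $q\neq a\rho^N$ is a polynomial of degree $N$. We regard it as a polynomial over the algebraic closure of $k(\eta)$.

\emph{Case 1: $\gamma>0$.} We use the formula
\begin{equation}\label{br}
\{t^rA(\rho),t^sB(\rho)\}=t^{r+s+\gamma}\,(sA'B-rAB').
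\end{equation}
Take $\theta\in F_0$ of positive order along $Z$, and put $\theta^{(n)}=\{\ell,\cdot\}^n\bar\theta$. Each $\theta^{(n)}$ is a power of $t$ times a polynomial in $\rho$. We have $\theta^{(1)}\neq0$, and $\theta^{(n)}=0$ for large $n$. Let $\theta^{(n)}$ be the last nonzero one. By \eqref{br}, the equation $\{\ell,\theta^{(n)}\}=0$ forces its roots in $\rho$ to be roots of $q$. Hence
\[
\ell\,\theta^{(n-1)}/\theta^{(n)}=t^{-\gamma}h(\rho),
\]
where $h$ is rational with finite poles only at roots of $q$. The bracket of $\ell$ with this element is $\ell$, that is,
\begin{equation}\label{ode}
N(1+\gamma)h'-\gamma\,h\,q'/q=1.
\end{equation}

Let $h$ have order $m\in\Z$ at a root of $q$ of multiplicity $m'$. The number $N(1+\gamma)m-\gamma m'$ is nonzero, because $0<\gamma m'<N(1+\gamma)$. So the left side of \eqref{ode} has order $m-1$ there, and $m=1$. Thus $h$ is a polynomial that vanishes at every root of $q$. The same comparison at infinity gives $\deg h=1$.

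It follows that $\ell=at^{-N}(E-\rho_0t^{-\gamma})^N$ with $\rho_0\neq0$. A bad term with $l=N-1$ has $\beta=0$. Hence $\rho_0\in k$ and $\gamma=\kappa\in e\Z$. Conjugation by $\exp(-\rho_0t^{-\gamma}/\gamma)$ sends $D$ to $D+\rho_0t^{-\gamma}$ and changes $\pd_y$ by terms of lower weight. It turns $\ell$ into $at^{-N}E^N$, and so it decreases $\kappa$. This is a contradiction.

\emph{Case 2: $\gamma=0$.} Now $\ell=t^{-N}q(E)$, and $q$ depends on $\eta$, say on $\eta_1$. Choose $0\neq\theta\in F_0$ with $\theta y_1\in F_0$. Write $X(\tau)=e^{\tau\ad L}X\in\cA[[\tau]]$. Then
\[
\theta(\tau)\big(y_1(\tau)-y_1\big)=(\theta y_1)(\tau)-\theta(\tau)y_1
\]
is a polynomial in $\tau$. The commutator $[L,y_1]$ has weight $\wt L-\kappa-\ep$ and leading form $\pd\ell/\pd\eta_1$. In the coefficient of $\tau^n$ on the left, take the component of weight $\wt\theta+n(\wt L-\kappa)-\ep$. We find that
\[
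e^{\tau\{\ell,\cdot\}}\bar\theta\cdot\int_0^\tau e^{\tau'\{\ell,\cdot\}}\frac{\pd\ell}{\pd\eta_1}\,d\tau'
\]
is a polynomial in $\tau$. The first factor is a nonzero polynomial, so the integral is rational in $\tau$.

Since $\{\ell,E\}=N\ell$, the integrand is $\ell\,g(E+N\ell\tau')$, where
\[
g(E)=\frac{\pd q/\pd\eta_1}{q}=-\sum_{i=1}^N\frac{\pd\rho_i/\pd\eta_1}{E-\rho_i}
\]
and the $\rho_i$ are the roots of $q$. The function $g$ is nonzero, so it has a nonzero residue and no rational antiderivative. This contradiction shows that $\kappa=0$.
\end{proof}

Put $b_n(D)=\prod_{i=0}^{n-1}b(D-iN)$, so that
\begin{equation}\label{power}
t^{nN}L^n=a^nb_n(D)+O(t).
\end{equation}
Let $\mu(\la)$ be the multiplicity of $\la$ as a root of $b_n$ for large $n$. Then $\mu(\la)\leq N$. We shall use the identity
\begin{equation}\label{binom}
L^nX=\sum_i\binom ni(\ad L)^i(X)\,L^{n-i}.
\end{equation}

\begin{Lemma}\label{const}
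The polynomial $b$ has constant coefficients.
\end{Lemma}

\begin{proof}
Let $y$ be one of the $y_i$. Since $K$ is dense in $k((u))$, Proposition~\ref{group}(ii) provides an operator $X=t^m(g\,\pd_y+O(t))$, with $g\in k^\times$, in the conjugated algebra $e^{-\varphi}Fe^\varphi$. Suppose that $(\ad L)^{r+1}X=0$. By \eqref{binom}, $L^nX\in\cA L^{n-r}$. Taking the lowest power of $t$ shows that
\[
b_n(D+m)\,\pd_y=\pd_y\circ b_n(D+m)-\frac{\pd b_n}{\pd y}(D+m)
\]
is divisible on the right by $b_{n-r}(D)$. So $b_{n-r}(D)$ divides both $b_n(D+m)$ and $(\pd b_n/\pd y)(D+m)$ in $k[D]$.

A root of $b_n$ that depends on $y$ has multiplicity exactly one less in $\pd b_n/\pd y$. Thus, if $\mu(\la)>0$ and $\pd\la/\pd y\neq0$, then $\mu(\la+m)\geq\mu(\la)+1$. Iterating contradicts $\mu\leq N$.
\end{proof}

\subsection{Formal solutions}
Let $\DD$ be the skew field of fractions of $k[\pd_y]$. Consider finite sums of formal series
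\[
f=\sum_{\la\in\la_0+e\Z_{\geq0}}t^\la f_\la(\log t),\qquad f_\la\in\DD[\log t],\quad\la_0\in\C.
\]
The algebra $\cA$ acts on them, with $k[\pd_y]$ acting on the coefficients by left multiplication. This action commutes with right multiplication by $\DD$, which lets us count dimensions as for ordinary differential equations. Let $\val f$ be the least real part of an exponent occurring in $f$.

Given a finitely supported function $\nu:\C/e\Z\to\Z_{\geq0}$, let $\cN_r(\nu)$ be the space of series with $\val f\geq r$ and $\deg f_\la<\nu(\la)$ for all $\la$. The next lemma is a statement about $\cA$ alone, and does not depend on how the coordinates were chosen.

\begin{Lemma}\label{lattice}
Let $L\in\cA$ have the form \eqref{form} with $b\in\C[D]$. Let $B\subset\cA$ be a subalgebra on which $\ad L$ is locally nilpotent. Assume that the orders in $t$ of the nonzero elements of $B\cap k[[u]]$ generate $e\Z$. Let $\nu(\la)$ be the number of roots of $b$ in $\la+N\Z$, counted with multiplicity.

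Then $\nu$ has period $e$, and $\sum_{\la\in\C/e\Z}\nu(\la)=e$. The space
\[
\Gamma=\{f:\ \inf_n\val L^nf>-\infty\}
\]
is stable under $B$, and $\cN_r(\nu)\subset\Gamma\subset\cN_{-r}(\nu)$ for large $r$.
\end{Lemma}

\begin{proof}
Stability under $B$ follows from \eqref{binom}. The space $\Gamma$ is also stable under $L$ and under $\pd/\pd(\log t)$. We may treat each class of exponents modulo $e$ separately.

We claim that the leading terms of elements of $\Gamma$ are exactly the $t^\la f_\la$ with $\deg f_\la<\mu(\la)$. If $\deg f_\la\geq\mu(\la)$, then \eqref{power} gives $\val L^nf=\re\la-nN$ for all $n$, so $f\notin\Gamma$. If $\deg f_\la<\mu(\la)$, then some $b_n(D)$ kills $t^\la f_\la$. As $b_n(D)$ is surjective on each space $t^{\la'}\DD[\log t]$, we can solve $L^nf=0$ recursively with this leading term. The solution lies in $\Gamma$, which proves the claim. This solution has bounded degree in $\log t$, since the degree can increase only at roots of $b_n$.

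In particular, $\val$ has a lower bound $r_0$ on $\Gamma$. So $\Gamma$ is defined by the inequalities $\val L^nf\geq r_0$, and it is closed in the $t$-adic topology. Its elements of bounded degree in $\log t$ are dense in it.

Multiplication by a function in $B$ of order $m$ shows that $\mu(\la+m)\geq\mu(\la)$. Since $\mu(\la)=\nu(\la)$ for large $\re\la$, we get $\nu(\la+m)\geq\nu(\la)$. Equality holds because $\nu$ has period $N$. Hence $\nu$ has period $e$. Its sum over $\C/N\Z$ is $N$, so its sum over $\C/e\Z$ is $e$.

It remains to bound the logarithms. Fix a class modulo $e$, on which $\nu=\nu_0$. By the claim, the part of $\Gamma$ in this class, taken modulo series with $\val\geq n$, has dimension $\nu_0n/e+O(1)$ over $\DD$. Suppose that $(\log t)^{\nu_0}$ or a higher power occurs in it. By density and differentiation, it contains a series $f$ of degree exactly $\nu_0$ in $\log t$. For each large $m\in e\Z$ choose a function $g_m\in B$ of order $m$. The series
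\[
g_m\Big(\frac{\pd}{\pd\log t}\Big)^if,\qquad 0\leq i\leq\nu_0,\quad m<n-O(1),
\]
are linearly independent modulo $\val\geq n$. To see this, look first at the highest power of $\log t$ in a relation, and then at the lowest power of $t$. There are $(\nu_0+1)n/e-O(1)$ of these series, which is too many. Thus $\Gamma\subset\cN_{-r}(\nu)$ for large $r$.

For large $r$, every leading term of $\cN_r(\nu)$ occurs in $\Gamma$. Successive approximation now gives $\cN_r(\nu)\subset\Gamma$.
\end{proof}

Let $\wt_0$ be the weight on $\cA$ for which $k$, $t$, $\pd_t$, $\pd_{y_i}$ have weights $0,-1,1,1$. Its graded ring is a domain, so $\wt_0(XY)=\wt_0X+\wt_0Y$. The inequality $\wt_0X\leq\ord X+C$ says that the terms of order $\ord X-i$ have poles of order at most $C+i$. This condition is unchanged by holomorphic changes of coordinates.

\begin{Lemma}\label{poles}
Let $\sum\nu=e$ and $r\geq0$. If $X\in\cA$ maps $\cN_r(\nu)$ into $\cN_{-r}(\nu)$, then $\wt_0X\leq\ord X+2r+e$.
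\end{Lemma}

\begin{proof}
Write $X=\sum t^{-m}X_{m,\beta}(D)\pd_y^\beta$ with $X_{m,\beta}\in k[D]$, and apply it to the monomials $t^\la(\log t)^i$ in $\cN_r(\nu)$. We see that $X_{m,\beta}$ vanishes to order at least $\nu(\la)$ at every $\la$ with $r\leq\re\la<m-r$. So a nonzero $X_{m,\beta}$ has degree at least $m-2r-e$. The weight $m+|\beta|$ of the corresponding term is then at most $\ord X+2r+e$.
\end{proof}

\begin{Proposition}\label{local}
The operator $L$ has the form \eqref{form}, with $b\in\C[D]$, without any conjugation.
\end{Proposition}

\begin{proof}
Take $\varphi$ from Lemma~\ref{regular}. By Lemmas \ref{const}--\ref{poles}, $\wt_0X-\ord X$ is bounded above on $e^{-\varphi}Fe^\varphi$. Applying this to the powers of $X$ gives $\wt_0X\leq\ord X$. In particular, for every $i$, the terms of order $N_i-1$ in $e^{-\varphi}L_ie^\varphi$ have at most simple poles. So $\omega_\xi+d\varphi$ has at most a simple pole along $Z$. By Proposition~\ref{group}(iii), the same is true of $d\varphi$. Hence $\varphi=0$.
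\end{proof}

\section{Bispectrality}\label{s4}

We first assemble the local results. Nothing is assumed at infinity.

\begin{Theorem}\label{structure}
Let $\bL$ be a noncharacteristic system that is bispectral, or merely satisfies the ad-condition. After $\bL$ is replaced by an equivalent system, there are a finite group $W\subset GL(V)$, a parameter $c$ and a nonzero $\delta\in\C[V]^W$ such that
\[
KF=R\qquad\text{and}\qquad \delta F\delta\subset H(W,c).
\]
The replacement preserves asymptotic constancy.
\end{Theorem}

\begin{proof}
Start with the system of Proposition~\ref{group} and its polar set $\Sigma$, which we keep fixed. All operators are $W$-invariant, so it is enough to consider one hypersurface $Z$ from each orbit in $\Sigma$. Choose $L=L_j$ noncharacteristic for $Z$. Proposition~\ref{local} and Lemma~\ref{lattice} give a function $\nu$. Let $\la_0,\dots,\la_{e-1}\in\C$ represent the classes modulo $e$, each taken $\nu$ times.

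Conjugate $\bL$ by a complex power of an invariant polynomial that vanishes exactly on the orbit of $Z$. This shifts all the $\la_i$ by one constant, which we can prescribe, and does not change $b$ at the other orbits. It preserves \eqref{form}, asymptotic constancy, and parts (i), (ii), (iv) of Proposition~\ref{group}. So we may assume that $\sum_i\la_i=e(e-1)/2$ for every $Z$.

If $Z=\{\alpha=0\}$ is a mirror, let $\chi$ be the character by which $W_Z$ acts on $\alpha$, and put
\[
\hat c_i=\sum_{1\neq w\in W_Z}c(w)\chi(w)^{-i}.
\]
Otherwise put $\hat c_i=0$. The numbers $\hat c_0,\dots,\hat c_{e-1}$ are arbitrary subject to having sum zero. Distinct elements of $W_Z$ have distinct determinants, so they are not conjugate in $W$. We can therefore define a conjugation-invariant $c$ by requiring
\[
\hat c_i=i-\la_i,\qquad 0\leq i<e,
\]
for the chosen $Z\in\Sigma$, and $c=0$ on reflections whose mirrors are not in $\Sigma$. The operators in $H=H(W,c)$ then have poles only along $\Sigma$.

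By \eqref{dunkl}, $\wt_0L_{p_j}\leq N$. Hence $t^NL_{p_j}=a\,b^0(D)+O(t)$ with $b^0\in k[D]$ monic. We claim that
\[
b^0(D)=\prod_{i=0}^{N-1}(D-i+\hat c_i).
\]
This is clear if $Z$ is not a mirror. If it is, let a function vanish to order at least $m$ along the whole orbit of $Z$, and let $g\alpha^m$ be its term of order $m$ along $Z$. Then $T_v$ turns that term into $\alpha(v)(m+\hat c_{-m})g\alpha^{m-1}$. Applying $p_j(T)$ to large powers of $u$ gives the claim. Thus $L$ and $L_{p_j}$ have the same function $\nu$.

Apply Lemma~\ref{lattice} to $(L,F)$ and to $(L_{p_j},H)$. We get an $F$-stable space $\Gamma$ and an $H$-stable space $\Gamma^0$, both lying between $\cN_r(\nu)$ and $\cN_{-r}(\nu)$. One value of $r$ serves for all $Z$. Take $\delta_0\in\C[V]^W$ vanishing exactly on $\Sigma$, to order at least $2r$ on each component. Then $\delta_0\Gamma^0\subset\Gamma$. So every element of the $(F,H)$-bimodule
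\[
M=F\delta_0H\subset R
\]
maps $\Gamma^0$ into $\Gamma$. By Lemma~\ref{poles}, the principal symbols of the elements of $M$ have poles of bounded order along $\Sigma$. They have no other poles. By (H1),
\begin{equation}\label{grM}
\operatorname{gr}M\subset\delta_0^{-n}\operatorname{gr}H\qquad\text{for some } n.
\end{equation}
Therefore $M$ is a finitely generated right $H$-module. By (H1) and induction on the order, left multiplication by a power of $\delta_0$ takes each generator into $H$. A large power of $\delta_0$ is the required $\delta$.
\end{proof}

\begin{Theorem}\label{main}
Let $\bL$ be a noncharacteristic, asymptotically constant system. The following are equivalent.
\begin{itemize}
\item[(a)] $\bL$ is bispectral.
\item[(b)] $\bL$ satisfies the ad-condition.
\item[(c)] There are a finite group $W\subset GL(V)$, a parameter $c$, polynomials $P_j\in\C[V^*]^W$ and a nonzero $S\in R$ such that, after $\bL$ is replaced by an equivalent system, $L_j\in R$ and
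\begin{equation}\label{shift}
L_jS=S\,L_{P_j},\qquad j=1,\dots,d.
\end{equation}
\end{itemize}
\end{Theorem}

\begin{proof}
The implication (a)$\Rightarrow$(b) is Lemma~\ref{adc}.

(b)$\Rightarrow$(c). Take $W$, $c$ and $M$ from the preceding proof. Let $\deg X$ denote the largest degree of a coefficient of $X$. Write $L_j=P_j(\pd)+X_j$ with $\deg X_j<0$. Since $L_j$ is $W$-invariant, so is $P_j$. For nonzero $X\in R$ we have $\deg[P_j(\pd),X]<\deg X$, and hence
\[
\deg(L_jX-XL_{P_j})<\deg X.
\]
By \eqref{grM}, $\deg$ is bounded below on $M\setminus\{0\}$. An element $S$ of least degree satisfies \eqref{shift}.

(c)$\Rightarrow$(a). We work in the skew field of fractions of $H$. Write $L^0_j=L_{P_j}$. Let $K'$ be the fraction field of the algebra of all $L_P$, and let $K''=\C(L_1^0,\dots,L_d^0)$. The top form of $P_j$ is $p_j$, so $K'/K''$ is a finite extension.

By (H2), the localization $R'=HK'=HK''$ is a ring. The map $\fb$ extends to an anti-isomorphism from $R'$ onto the ring of $W$-invariant operators in $z\in V^*$ with rational coefficients. By (H1), the $(R,R')$-bimodule
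\[
\cE=RR'=KHK'=RK''
\]
is finitely generated over the Noetherian domain $K\otimes_\C K'$, and so also over $K\otimes_\C K''$.

We need one observation. A nonzero ideal of $K\otimes K'$ or $K\otimes K''$ that is stable under the derivations of $K$ is the unit ideal. Indeed, take a nonzero element $\sum k_i\otimes k_i'$ of least length, with $k_1=1$. Its derivatives are shorter, so they vanish and all $k_i$ are constant. Thus a finitely generated torsion module with a compatible action of $R$ is zero, as one sees from its annihilator.

The operators of order at most $n$ span a space of dimension $O(n^{d-1})$ over $K$ in $R/RS$. So for each $X\in R$, the elements $X(L^0)^\beta$ are linearly dependent over $K$ modulo $RS$. Hence $\cE/RSK''$ is a torsion module, and it vanishes. By \eqref{shift}, $RS$ is stable under right multiplication by the $L^0_j$. We conclude that
\begin{equation}\label{QS}
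QS=q(L^0_1,\dots,L^0_d)
\end{equation}
for some $Q\in R$ and some polynomial $q\neq0$.

We now use the factorization argument of \cite{BHY,KR}. Choose $0\neq\delta\in\C[V]^W$ with $\delta S\in H$ and $Q\delta\in H$. For $g\in\C[V]^W$,
\[
S^{-1}\delta^2g\,S=q(L^0)^{-1}(Q\delta)\,g\,(\delta S)\in R'.
\]
The functions $\delta^2g$ generate $K$. So there are algebraically independent $\theta_1,\dots,\theta_d$ with $\theta_jS=S\Theta_j$ and $\Theta_j\in R'$.

It remains to find $\psi$. Let $X\otimes\fb(Y)$ act on $\cE$ by multiplying by $X$ on the left and $Y$ on the right. By the observation, $\cE$ has no torsion over $K\otimes K'$. Thus $S$ is a nonzero vector in the finite-dimensional space $\C(x,z)\otimes_{K\otimes K'}\cE$, which carries a flat connection. In a basis beginning with $S$, the connection gives an integrable first-order system with rational coefficients. Near a generic point this system has a holomorphic solution with first component $\psi\neq0$. Every operator that kills $S$ kills $\psi$. Therefore
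\[
L_j\psi=P_j(z)\psi,\qquad \fb(\Theta_j)\psi=\theta_j(x)\psi.\qedhere
\]
\end{proof}

\begin{Remark}
From \eqref{shift} and \eqref{QS} we get $SQ=q(L_1,\dots,L_d)$ and $QL_j=L_j^0Q$. So $\bL$ is a Darboux transform in the usual sense of exchanging two factors. Every joint eigenfunction whose eigenvalue is not a zero of $q$ is $S$ applied to a Calogero--Moser eigenfunction. If no reflection preserves all the $p_j$, then $L_{P_j}=P_j(\pd)$, and $Se^{\langle x,z\rangle}$ is a joint eigenfunction. This case is an analogue in $d$ variables of Wilson's theorem \cite{W}.
\end{Remark}

\section{Polar hypersurfaces and Schr\"odinger operators}\label{s5}

In this section $\bL$ is bispectral, noncharacteristic and asymptotically constant. For Schr\"odinger operators intertwined with the Laplacian, the conclusions below are due to Berest and Veselov \cite{BV} and to Chalykh, Feigin and Veselov \cite{CFV}.

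\begin{Theorem}\label{hyper}
If $p_1,\dots,p_d$ have no common zero other than $0$, then $\bL$ is equivalent to a system with rational coefficients whose poles lie on finitely many affine hyperplanes.
\end{Theorem}

\begin{proof}
We use the hypothesis on the $p_j$ only in the last paragraph. Let $s_j^0$ and $\omega^0_\xi$ be attached to the $L_j^0=L_{P_j}$ as in \eqref{omega}. The subleading terms of \eqref{shift} give $d_x\log\sigma(S)=\omega_\xi^0-\omega_\xi$. The poles in $x$ of the right side do not move with $\xi$. Hence $\sigma(S)=g(x)\sigma_0(\xi)$, where $W$ multiplies $g$ by constants. Replace $S$ by $g^{-1}S$ and $L_j$ by $g^{-1}L_jg\in R$. Then $\sigma(S)=\sigma_0(\xi)$ and $s_j=s^0_j$.

Let $Z=\{t=0\}$ be a polar hypersurface of the new system that is not a mirror. Then $S$ has a pole along $Z$. Otherwise the highest singular part of some $L_j$, multiplied by $\sigma_0$, could not cancel in \eqref{shift}. Let $\rho$ be the highest homogeneous part of the full symbol of $S$ that is singular along $Z$. Its degree $m$ is less than $\deg\sigma_0$.

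Write $S=S'+S''$, where $S''$ consists of the terms of order at most $m$. Split $L_j=L_j'+L_j''$ in the same way at its highest singular part. Modulo regular operators, \eqref{shift} reads
\[
L_j''S+(L_j'S''-S''L_j^0)\equiv0.
\]
The expression in parentheses has order at most $N_j+m-1$, and its symbol in that order is $\{p_j,\rho\}$. The principal symbol of $L_j''S$ is a singular multiple of $\sigma_0$, unless $L_j''=0$. It follows that $\{p_j,\rho\}$ is a multiple of $\sigma_0$ modulo regular symbols.

Let $\rho_0\in\C(Z)[\xi]$ be the leading polar coefficient of $\rho$. Then $\sigma_0$ divides $\rho_0\{p_j,t\}|_Z$ for every $j$, but it does not divide $\rho_0$. So $\sigma_0$ has an irreducible factor $\sigma_1\in\C[\xi]$ such that
\begin{equation}\label{divides}
\sigma_1(\xi)\ \text{ divides }\ dt(v_j(\xi))|_Z\quad\text{for all } j.
\end{equation}

The map $(p_1,\dots,p_d)$ is finite. At a generic point of $\sigma_1=0$, the vectors $v_j(\xi)$ therefore span a space of dimension at least $d-1$. By \eqref{divides}, these constant vectors are tangent to $Z$ everywhere. So $Z$ is a hyperplane.
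\end{proof}

Let $(\cdot,\cdot)$ be the standard bilinear form, and let $\Delta$ be the Laplacian.

\begin{Theorem}\label{schr}
Suppose that $L_1=\Delta-U(x)$. After a translation,
\begin{equation}\label{pot}
U=\mathrm{const}+\sum_Z\frac{m_Z(m_Z+1)(\alpha_Z,\alpha_Z)}{\big((\alpha_Z,x)+a_Z\big)^2},
\end{equation}
where $Z=\{(\alpha_Z,x)+a_Z=0\}$ runs over finitely many nonisotropic hyperplanes. The potential is invariant under a finite Coxeter group. If $Z$ is not one of its mirrors, then $m_Z$ can be taken in $\Z_{\geq0}$, and $U(x)-U(w_Zx)$ vanishes to order at least $2m_Z$ along $Z$. Here $w_Z$ is the orthogonal reflection in $Z$.
\end{Theorem}

\begin{proof}
Pass to the equivalent system used in the preceding proof. The group $W$ preserves $p_1=(\xi,\xi)$. So its reflections are orthogonal, have nonisotropic mirrors, and generate a finite Coxeter group. The operator $L_{p_1}$ is $\Delta$ minus a function \cite[Section 2]{BC}. Thus $s_1=s_1^0$ does not depend on $x$, and the total conjugation is by the exponential of a linear function. In particular it does not change the poles, and $U$ is $W$-invariant.

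Let $Z$ be a pole that is not a mirror. By \eqref{divides} with $j=1$, its conormal has a constant direction $\alpha$, and $\sigma_1$ is proportional to $(\alpha,\xi)$. If $(\alpha,\alpha)=0$, then \eqref{divides} at $\xi=\alpha$ and Euler's identity give $p_j(\alpha)=0$ for all $j$. This is excluded. So all poles are nonisotropic hyperplanes, and $L_1$ is noncharacteristic for them.

After the normalization of Proposition~\ref{group}, we have conjugated only by powers of polynomials and by an exponential of a linear function. So Proposition~\ref{local} gives \eqref{form} for $\Delta-U$, with constant $b$. In orthonormal coordinates $(t,y)$ with $Z=\{t=0\}$, this says that
\[
U=\frac{m(m+1)}{t^2}+\sum_{l\geq1}U_l(y)\,t^{l-2},\qquad m\in\C.
\]
If $Z$ is a mirror, then $U_1=0$ by symmetry.

Otherwise apply Lemma~\ref{lattice} in these coordinates, with $e=1$ and $k=\C(Z)$. Since $\nu$ has period $1$, the roots $-m$ and $m+1$ of $b$ differ by an odd integer. We may take $m\in\Z_{\geq0}$. Moreover $\Gamma$ contains no logarithms. Hence $L_1f=0$ has a solution $f=t^{-m}\sum_{i\geq0}f_it^i$ with $f_i\in\DD$ and $f_0=1$. Its coefficients satisfy
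\[
i(2m+1-i)f_i=\Delta_yf_{i-2}-\sum_{l\geq1}U_lf_{i-l}.
\]
The same holds for $L_1+z$ with any $z\in\C$. So we may replace $\Delta_y$ by $\Delta_y+z$, and regard $f_0,\dots,f_{2m}$ as polynomials in $z$.

We finish as in \cite{DG,CFV}. Suppose that $l\leq2m+1$ is the least odd index with $U_l\neq0$. By induction on $i\leq2m$, the leading term of $f_i$ in $z$ is a positive multiple of $z^{i/2}$ for even $i$. For odd $i\geq l$ it is a negative multiple of $U_lz^{(i-l)/2}$, and for odd $i<l$ we have $f_i=0$. At $i=2m+1$, the left side of the recursion vanishes and the right side does not. Hence $U_1=U_3=\dots=U_{2m+1}=0$, which gives the stated vanishing.

The difference between $U$ and the sum in \eqref{pot} now has no poles and has degree at most $0$. It is constant.
\end{proof}

These are the conditions defining the generalized locus configurations of \cite{BC}, with affine hyperplanes allowed. Berest and Chalykh take them as the input for their construction. Theorem~\ref{schr} shows that bispectrality forces them.

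\section{Some examples}\label{s6}

\subsection{}
The noncharacteristic condition cannot be dropped from Theorem~\ref{main}. The function $\psi=\exp\big(x_1z_1+x_2z_2+1/(x_1z_2)\big)$ satisfies
\begin{align*}
(\pd_{x_1}\pd_{x_2}+x_1^{-2})\psi&=z_1z_2\psi,&\pd_{x_2}\psi&=z_2\psi,\\
(\pd_{z_1}\pd_{z_2}+z_2^{-2})\psi&=x_1x_2\psi,&\pd_{z_1}\psi&=x_1\psi.
\end{align*}
The system in $x$ is bispectral and asymptotically constant, but its pole $x_1=0$ is characteristic. Only the identity preserves both $\xi_1\xi_2$ and $\xi_2$. So (c) would give joint eigenfunctions of the form $g(x)\,r(x,z)e^{\langle x,z\rangle}$, with $r$ rational. This is impossible, because generic joint eigenfunctions are multiples of $\psi$, whose essential singularity depends on $z_2$.

\subsection{}
The construction of Berest and Kasman \cite{BK} works for every $(W,c)$. It shows that, without the hypothesis of Theorem~\ref{hyper}, poles can lie on any invariant hypersurface.

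Take $0\neq\tau\in\C[V]^W$. Choose algebraically independent homogeneous $P,P_2,\dots,P_d\in\C[V^*]^W$ such that $P$ is nonzero on the generic conormals of the mirrors and of the components of $\tau=0$. Put $P_1=1$ and $S=\tau L_P\tau^{-1}$. By \eqref{binom}, $L_P^n\tau=YL_P$ for large $n$, with $Y\in H$. Then $Q=Y\tau^{-1}$ satisfies $QS=L_P^n$. The operators
\[
L_j=SL_{P_j}Q,\qquad j=1,\dots,d,
\]
form a noncharacteristic, asymptotically constant system with $L_jS=SL_{P^nP_j}$. It is bispectral by Theorem~\ref{main}.

The operator $S$ has a pole on each component of $\tau=0$ that is not a mirror. So does some $L_j$. Otherwise the computation in the proof of Theorem~\ref{hyper} would make every $\{p_j,\rho\}$ regular there, which is impossible since the $v_j$ span $V$.

\subsection{}
The Airy system $L_j=\pd_{x_j}^2-x_j$ is bispectral, with $\psi=\prod_j\mathrm{Ai}(x_j+z_j)$. It is not asymptotically constant, so it lies outside Theorem~\ref{main}. Theorem~\ref{structure} applies to it, and in this case $F=H$ is the Weyl algebra.

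\begin{thebibliography}{99}

\bibitem{BHY} B.~Bakalov, E.~Horozov and M.~Yakimov, {\em General methods for constructing bispectral operators}, Phys. Lett. A 222 (1996), 59--66 (arXiv:q-alg/9605011).

\bibitem{BC} Yu.~Berest and O.~Chalykh, {\em Deformed Calogero--Moser operators and ideals of rational Cherednik algebras}, Comm. Math. Phys. 400 (2023), 133--178 (arXiv:2002.08691).

\bibitem{BK} Yu.~Berest and A.~Kasman, {\em $\mathcal D$-modules and Darboux transformations}, Lett. Math. Phys. 43 (1998), 279--294 (arXiv:solv-int/9710019).

\bibitem{BV} Yu.~Berest and A.~P.~Veselov, {\em On the structure of singularities of integrable Schr\"odinger operators}, Lett. Math. Phys. 52 (2000), 103--111.

\bibitem{CFV} O.~A.~Chalykh, M.~V.~Feigin and A.~P.~Veselov, {\em Multidimensional Baker--Akhiezer functions and Huygens' principle}, Comm. Math. Phys. 206 (1999), 533--566.

\bibitem{D} J.~Dixmier, {\em Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France 96 (1968), 209--242.

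\bibitem{DG} J.~J.~Duistermaat and F.~A.~Gr\"unbaum, {\em Differential equations in the spectral parameter}, Comm. Math. Phys. 103 (1986), 177--240.

\bibitem{DO} C.~F.~Dunkl and E.~M.~Opdam, {\em Dunkl operators for complex reflection groups}, Proc. London Math. Soc. (3) 86 (2003), 70--108.

\bibitem{EG} P.~Etingof and V.~Ginzburg, {\em Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002), 243--348 (arXiv:math/0011114).

\bibitem{EM} P.~Etingof and X.~Ma, {\em Lecture notes on Cherednik algebras}, arXiv:1001.0432.

\bibitem{H} E.~Horozov, {\em Bispectral operators of prime order}, Comm. Math. Phys. 231 (2002), 287--308 (arXiv:math-ph/0206029).

\bibitem{HM} E.~Horozov and T.~Milanov, {\em Fuchsian bispectral operators}, Bull. Sci. Math. 126 (2002), 161--192 (arXiv:math/0102093).

\bibitem{I} P.~Iliev, {\em Meixner polynomials in several variables satisfying bispectral difference equations}, Adv. in Appl. Math. 49 (2012), 15--23.

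\bibitem{KR} A.~Kasman and M.~Rothstein, {\em Bispectral Darboux transformations: the generalized Airy case}, Phys. D 102 (1997), 159--176.

\bibitem{T} K.~Taniguchi, {\em On the symmetry of commuting differential operators with singularities along hyperplanes}, Int. Math. Res. Not. 2004, no. 36, 1845--1867 (arXiv:math-ph/0309011).

\bibitem{W} G.~Wilson, {\em Bispectral commutative ordinary differential operators}, J. Reine Angew. Math. 442 (1993), 177--204.

\end{thebibliography}
\end{document}
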